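# The Aganagic–Vafa conjecture holds for disc potentials and fails for recurrences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aganagic and Vafa predicted that the augmentation variety of knot contact homology is the classical limit of the colored HOMFLY-PT invariants. We prove that, for every knot, the HOMFLY-PT disc potential parametrizes a branch of the augmentation variety. Consequently the mirror curve of every knot is algebraic, and Ng's conjectural formula for a specialization of the HOMFLY-PT polynomial holds on an explicit branch. We also prove that the two- and three-variable augmentation polynomials always exist. Finally, we show that the augmentation polynomial need not equal the classical limit of the colored HOMFLY-PT recurrence. There are infinitely many counterexamples, beginning with the (2,11)-cable of the trefoil.

## 1. Introduction

### 1.1. Augmentations

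Let the knot $K$ be the closure of a braid $B\in B_n$ of writhe $w$. Let $N_+$ and $N_-$ be the upper and lower unitriangular matrices with off-diagonal entries $a_{ij}$. Put
$$A=N_+-\mu N_-,\qquad \hat A=UN_+-\mu N_-,\qquad \Lambda=\operatorname{diag}(\lambda\mu^wU^{-(w-n+1)/2},1,\dots,1).$$
Introduce symbols $m_i,d_j$, paired by $m_id_j=-A_{ij}$. The generator $\sigma_k$ acts by
$$m_k\mapsto m_{k+1}-a_{k+1,k}m_k,\quad m_{k+1}\mapsto m_k,\quad d_k\mapsto d_{k+1}-d_ka_{k,k+1},\quad d_{k+1}\mapsto d_k.\tag{1}$$
It fixes the other symbols, and its action on the $a_{ij}$ is determined by the pairing. The braid $B$ then acts by
$$m_i\mapsto\sum_k\Phi^L_{ik}m_k,\qquad d_j\mapsto\sum_kd_k\Phi^R_{kj},\qquad A\mapsto\Phi^LA\Phi^R.$$
Here $\Phi^L,\Phi^R$ are Ng's invertible matrices; see [C, §2.2].

An *augmentation* is a solution in a commutative ring, with $\lambda,\mu,U$ invertible, of
$$\hat A=\Lambda\Phi^LA,\qquad A=\hat A\Phi^R\Lambda^{-1}.\tag{2}$$
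This is the definition in [N], whose third relation follows from these two.

The *augmentation variety* $V_K\subset(\mathbb C^*)^3$ consists of the values $(\lambda,\mu,U)$ of complex augmentations. If $\dim V_K=2$, the reduced equation of its two-dimensional part is the *augmentation polynomial* $\mathrm{Aug}_K$. The two-variable polynomial is defined likewise from the slice $U=1$, if that slice has dimension one.

By Chevalley's theorem and the Nullstellensatz, a generic point of a component of $\overline{V_K}$, with coordinates in an algebraically closed field, lifts to an augmentation in that field. The same holds for slices.

### 1.2. HOMFLY-PT invariants

Put $z=q-q^{-1}$. We use the framed skein relation $c-c^{-1}=z$, where $c$ is the positive crossing. A positive kink has value $a$, and the unknot has value $(a-a^{-1})/z$. Throughout, $U=a^{-2}$.

Let $P_k\in\mathbb Q(q)[a^{\pm1}]$ be the unreduced invariant of zero-framed $K$, colored by the $k$th symmetric power. Set
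$$\Psi(x)=\sum_{k\ge0}P_kx^k.$$
Write $\mathsf p_K(U)$ for the ordinary HOMFLY-PT polynomial at $q=1$, normalized to be $1$ on the unknot.

A *recurrence* for $K$ is an operator $\mathcal R=\sum_j\alpha_j(M,a,q)L^j$, with Laurent polynomial coefficients, such that
$$\sum_j\alpha_j(q^{2k},a,q)P_{k+j}=0\quad\text{for all large }k.$$
Nonzero recurrences exist [GLL]. The *classical limit* of $\mathcal R$ is
$$\overline{\mathcal R}=\sum_j\alpha_j(\mu,a,1)(a\lambda)^j.$$
For the minimal recurrence, this is the *$Q$-deformed $A$-polynomial*.

### 1.3. The conjectures and previous results

The conjecture of Aganagic and Vafa [AV], developed in [AENV] and [N, §5], has two forms.

* **Disc form.** For $q=e^{\hbar/2}$, write $\log\Psi=\hbar^{-1}W(x)+O(1)$. Then $\mu=\exp(xW'(x))$ parametrizes a branch of $V_K$.
* **Recurrence form.** The $Q$-deformed $A$-polynomial equals $\mathrm{Aug}_K$, up to multiplicities and factors independent of $\lambda$.

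Both presuppose that $\mathrm{Aug}_K$ exists. Existence is itself conjectured in [N] and, for two variables, in [C]. Ng also conjectured that, if the zeros of $\mathrm{Aug}_K$ near $(\lambda,\mu)=(0,U)$ are written as $\mu=U+f(U)\lambda+O(\lambda^2)$, then $f=(U-1)\mathsf p_K$ [N, §5].

The strongest previous results I know are the following.

* Cornwell [C] identified augmentations having $U=1$, $\mu\ne1$ with certain representations of the knot group. Diogo and Ekholm [DE] proved $\dim V_K\ge2$.
* Aganagic, Ekholm, Ng and Vafa [AENV] outlined a holomorphic-curve proof that the Gromov–Witten disc potential parametrizes a branch of $V_K$. Ekholm and Shende [ES] related curve counts to colored HOMFLY-PT invariants.
* Following the physical analysis of Gaiotto, Kannagi and Sanjurjo [GKS], Webster and Zaimi [WZ] proved that a skein-theoretic difference module specializes to abelianized degree-zero knot contact homology. They reduced the recurrence form to two conjectures about that module.
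* Hock and Shadrin [HS] identified the disc-potential curve with the augmentation curve for torus knots.
* Li, Li and Sun [LLS] disproved the analogous AJ conjecture for the colored Jones polynomial, using Whitehead doubles. That result concerns $\mathfrak{sl}_2$, whereas here $U$ is a free parameter.

### 1.4. New results

**Theorem A.** *For every knot and every $U_0\in\mathbb C^*$, the slice $V_K\cap\{U=U_0\}$ has dimension at most one. The slice $U=1$ has dimension one, and $\dim V_K=2$. Thus both augmentation polynomials exist.*

**Theorem B.** *Let $K$ be any knot.*

1. *The ratio $\Psi(q^2x)/\Psi(x)$ lies in $\mathbb Z[q^{\pm1},a^{\pm1}][[x]]$. Put $\lambda=1/(ax)$. The value of this ratio at $q=1$ is*
$$y=\exp(xW'(x))=1+(1-U)\sum_{k\ge1}\mathsf p_{K_{k,1}}(U)\lambda^{-k},$$
*where $K_{k,1}$ is the $(k,1)$-cable of $K$.*
2. *There is an augmentation in $\mathbb Z[a^{\pm1}]((x))$ with $(\lambda,\mu,U)=(1/(ax),\,y,\,a^{-2})$.*
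3. *The series $y$ is algebraic. Its irreducible polynomial divides both $\mathrm{Aug}_K$ and the classical limit of every recurrence for $K$.*
4. *The equation $\mathrm{Aug}_K=0$ has a branch $\mu=U+(U-1)\mathsf p_K(U)\lambda+O(\lambda^2)$.*

This proves the disc form. It also proves Ng's formula whenever his function $f$ is defined.

**Theorem C.** *Let $p\ge3$ be odd, and let $K_p$ be the $(2,4p-1)$-cable of the torus knot $T(2,p)$. There is an irreducible $\Gamma_p\in\mathbb C[\lambda^{\pm1},\mu^{\pm1},a^{\pm1}]$, involving both $\lambda$ and $\mu$, that divides the classical limit of every recurrence for $K_p$ but does not divide $\mathrm{Aug}_{K_p}$. For example,*
$$\Gamma_3=\lambda^2\mu^{26}+U^7\big((U-\mu^2)^2+2\mu^2\big)\lambda\mu^{11}+U^{14}.$$

Thus the recurrence form is false. The obstruction is a slope of the Newton polygon, so rescaling the variables by signs or powers of $a$ does not remove it. We do not decide whether every factor of $\mathrm{Aug}_K$ divides the $Q$-deformed $A$-polynomial.

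## 2. Representations for arbitrary $U$

We extend Cornwell's construction of representations to all $U$ by also removing the braid axis. The group of the link formed by $K$ and its axis is
$$G_B=\langle g_1,\dots,g_n,h\mid h^{-1}g_ih=B(g_i)\rangle,$$
where $\sigma_k$ sends $g_k\mapsto g_kg_{k+1}g_k^{-1}$ and $g_{k+1}\mapsto g_k$. The peripheral subgroup of the axis is generated by $h$ and $g=g_1\cdots g_n$. Let $\ell$ be the Seifert longitude of $K$ commuting with $g_1$.

**Proposition 2.1.** *An augmentation in a field $\mathbb F$ determines a representation $\rho:G_B\to GL_n(\mathbb F)$ and a basis $d_1,\dots,d_n$ such that*
$$\operatorname{im}(\rho(g_i)-1)\subset\mathbb Fd_i,\qquad \rho(g_i)d_i=\mu d_i,\qquad \rho(\ell)d_1=\lambda U^{-(w-n+1)/2}d_1.$$
*The matrices $T=\rho(h)$ and $C=\rho(g)$ satisfy*
$$(C-1)(T-1)=1-U.\tag{3}$$

*Proof.* Realize $d_j$ as the standard column vectors and $m_i$ as the rows of $-A$. Put $J_i=1+d_im_i$. Then $J_id_i=\mu d_i$ and $J_i^{-1}=1-\mu^{-1}d_im_i$. The substitution (1) becomes
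$$m_k\mapsto m_{k+1}J_k^{-1},\quad m_{k+1}\mapsto m_k,\quad d_k\mapsto J_kd_{k+1},\quad d_{k+1}\mapsto d_k.\tag{4}$$
It induces the Artin action on the $J_i$.

Set $T=\Lambda(\Phi^R)^{-1}$. By (2), $AT=\hat A$ and $\Phi^LA=\Lambda^{-1}AT$. Hence $B$ sends
$$d_j\mapsto\Lambda_{jj}T^{-1}d_j,\qquad m_j\mapsto\Lambda_{jj}^{-1}m_jT,\qquad J_j\mapsto T^{-1}J_jT.$$
So $g_i\mapsto J_i$, $h\mapsto T$ defines $\rho$.

Write $B(g_j)=\gamma_jg_{\pi(j)}\gamma_j^{-1}$, where $\gamma_j$ is the product of the meridians collected at undercrossings. By (4), $B$ sends $d_j$ to $\rho(\gamma_j)d_{\pi(j)}$. Therefore $\rho(h\gamma_j)d_{\pi(j)}=\Lambda_{jj}d_j$. The product
$$h\gamma_1\,h\gamma_{\pi(1)}\cdots h\gamma_{\pi^{n-1}(1)}$$
is the blackboard longitude $\ell g_1^w$. It acts on $d_1$ by $\det\Lambda$, which gives the stated eigenvalue of $\rho(\ell)$.

Finally, expanding the product gives
$$C=1+\sum_{s\ge1}\ \sum_{i_1<\dots<i_s}d_{i_1}(m_{i_1}d_{i_2})\cdots(m_{i_{s-1}}d_{i_s})m_{i_s}=1-N_+^{-1}A.$$
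Thus $A=N_+(1-C)$ and $\hat A=N_+(U-C)$. The identity $AT=\hat A$ is now (3). ∎

**Proof of the upper bounds in Theorem A.** We apply the standard isotropy argument for Goldman's form [G].

Suppose the slice $U=U_0$ is Zariski dense in $(\mathbb C^*)^2$. Then there is an augmentation in $\mathbb F=\overline{\mathbb C(\lambda,\mu)}$ with $U=U_0$ and with $\lambda,\mu$ independent. Extend $\partial_1=\lambda\partial_\lambda$ and $\partial_2=\mu\partial_\mu$ to $\mathbb F$, and put
$$\{\xi,\eta\}=\frac{\partial_1\xi\,\partial_2\eta-\partial_1\eta\,\partial_2\xi}{\xi\eta}.$$
This vanishes when $\xi$ and $\eta$ are algebraically dependent over $\mathbb C$.

The maps $u_s(\gamma)=(\partial_s\rho(\gamma))\rho(\gamma)^{-1}$ are cocycles for the adjoint action. Conjugating $\rho$ changes them by coboundaries. Consider
$$\omega=\operatorname{tr}(u_1\cup u_2)\in H^2(G_B;\mathbb F).$$
A torus with generators $\gamma,\gamma'$ has fundamental cycle $[\gamma|\gamma']-[\gamma'|\gamma]$. Simultaneous triangularization shows that $\omega$ takes the value $\sum_i\{\xi_i,\eta_i\}$ on it, where $(\xi_i,\eta_i)$ are the joint eigenvalues of $\rho(\gamma),\rho(\gamma')$.

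On the torus around the axis, every term vanishes by (3). On the torus around $K$, all meridian eigenvalues except $\mu$ equal $1$, so the value is $\pm\{\lambda,\mu\}=\pm1$. These two tori cobound the link exterior, a contradiction.

Every slice therefore has dimension at most one, and $\dim V_K\le2$. ∎

The slice $U=1$ contains the points $\lambda=1$, $\mu\neq1$, which come from one-dimensional representations [C]. The bound $\dim V_K\ge2$ follows from [DE], or from Theorem B(2) below. This gives Theorem A.

## 3. The planar limit is an augmentation

Cords appear as thin strands attached to a heavily colored knot in [GKS] and [WZ]. We prove that their expectation values have classical limits and that these limits factorize.

### 3.1. Local relations

Work in the idempotent completion of the HOMFLY-PT skein category over $\mathbb Q(q,a)$. It is a ribbon category. Let $V$ be its generator. Let $S^k$ be the image of the Hecke symmetrizer $e_k$, on which each positive crossing acts by $q$. Put $S^k=0$ for $k<0$. The twist on $S^k$ is $\theta_k=a^kq^{k(k-1)}$.

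Define
$$m=e_{k+1}:V\otimes S^k\to S^{k+1},\qquad d=(q^{2k}-1)e_k:S^k\to V\otimes S^{k-1}.$$
Let $\hat\mu$ act on $S^k$ by $q^{2k}$. On $V\otimes S^k$, let $J$ be the double braiding, and put $X=(1\otimes m)(c\otimes1)(1\otimes d)$. Then
$$md=\hat\mu-1,\qquad dm=qz+qX,\qquad J=1+q^{-1}X=q^{-2}(1+dm).\tag{5}$$

The first identity is immediate. With $[k]=(q^k-q^{-k})/z$, the second is the usual recursion
$$[k+1]e_{k+1}=q^{-k}(1\otimes e_k)+[k](1\otimes e_k)c_1(1\otimes e_k).$$
For the third, multiply
$$c_1\cdots c_kc_k\cdots c_1=1+z\sum_{i=1}^kc_i\cdots c_2c_1c_2\cdots c_i$$
on both sides by $1\otimes e_k$.

### 3.2. Regularity and factorization

A *diagram* $D$ is a ribbon graph consisting of:

* the zero-framed knot $K$, carrying a base point and finitely many coupons $m$ and $d$;
* thin strands colored $V$, each either a closed *loop* or a *cord* running from a coupon $d$ to a coupon $m$.

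Coloring the base point by $S^k$ determines all colors along $K$. Let $\operatorname{ev}_k(D)$ be the resulting evaluation, and put
$$\langle D\rangle=z^{\#\text{loops}}\sum_{k\ge0}x^k\operatorname{ev}_k(D).$$
For a thin component $\gamma$, let $D_\gamma$ be obtained by deleting all other thin components and their coupons. Write $\mathbb A=\mathbb Z[q^{\pm1},a^{\pm1}]$.

**Lemma 3.1.** *For every diagram, $\langle D\rangle/\Psi\in\mathbb A[[x]]$. Its value $E(D)$ at $q=1$ satisfies $E(D)=\prod_\gamma E(D_\gamma)$.*

*Proof.* Call $D$ *normal* if, starting at the base point, all coupons $d$ precede all coupons $m$. We use three moves.

(i) If $D$ is not normal, some $m$ is immediately followed by a $d$. Shrink the edge between them and apply (5):
$$\langle D\rangle=q\langle D_1\rangle+qz^\varepsilon\langle D_0\rangle.$$
In $D_1$ the two coupons are exchanged, and in $D_0$ they are removed. If they belong to the same cord, a new loop forms and $\varepsilon=0$. Otherwise $\varepsilon=1$. Both diagrams have fewer pairs in which an $m$ precedes a $d$. So repetition expresses $\langle D\rangle$ as an $\mathbb A$-combination of brackets of normal diagrams.

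(ii) If $D$ is normal with $s\ge1$ cords, move the base point to just after the last $d$, obtaining $D^*$. The color there is lower by $s$, so
$$\langle D\rangle=x^s\langle D^*\rangle.$$

(iii) Suppose $D$ has no cords. By (5), changing a crossing between a loop and $K$ changes $\langle D\rangle$ by $\pm q^{-1}z\langle D'\rangle$, where $D'$ is normal with one cord. Such changes split the loops from $K$. The split diagram has bracket $\Psi$ times $z^{\#\text{loops}}$ times the invariant of the link of loops. The product of the last two factors lies in $\mathbb Z[a^{\pm1},z]$, and at $z=0$ it is multiplicative over components [LM].

Let $\mathcal M$ be the $\mathbb A[x]$-span of all brackets. The three moves give $\mathcal M\subset\mathbb A\Psi+x\mathcal M$. Iterating this inclusion proves the first assertion.

For the second, put $\delta(D)=E(D)-\prod_\gamma E(D_\gamma)$. In (i), if the coupons belong to different cords, then $E(D)=E(D_1)$, and the one-component subdiagrams of $D$ and $D_1$ are isotopic. Hence $\delta(D)=\delta(D_1)$. If they belong to the same cord $\gamma$, apply the move to both $D$ and $D_\gamma$ to get $\delta(D)=\delta(D_1)+\delta(D_0)$.

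In (ii), each of the $s$ one-cord subdiagrams contributes one factor $x$, so $\delta(D)=x^s\delta(D^*)$. By (iii), $\delta(D)=0$ when there are no cords. Thus the $\mathbb Z[x]$-span $\mathcal N$ of all $\delta(D)$ satisfies $\mathcal N\subset x\mathcal N$, and so is zero. ∎

**Proof of Theorem B(1).** Let $O$ be the diagram with the single cord $md$. By (5), (ii) and the lemma,
$$\Psi(q^2x)/\Psi(x)=1+\langle O\rangle/\Psi\in1+x\mathbb A[[x]].$$
Taking logarithms shows that $W$ exists and that $y=\exp(xW')$.

Now apply (ii) and (i) alternately to $O$. Each round either closes the cord or extends it by one lap around $K$ and one positive crossing. The loop formed in round $k$ is the closure of $\sigma_1\cdots\sigma_{k-1}$ around $K$. It contributes
$$x^ka^{k-1}(a-a^{-1})\mathsf p_{K_{k,1}}=(1-U)\mathsf p_{K_{k,1}}\lambda^{-k}.$$
This gives the formula, which is the planar limit of an annular skein identity of Morton [M]. ∎

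Inserting $\hat\mu^{s}$ on any edge of $K$ replaces $\langle D\rangle(x)$ by a power of $q$ times $\langle D\rangle(q^{2s}x)$. So it preserves regularity and multiplies $E(D)$ by $y^s$.

### 3.3. Proof of Theorem B(2)

Consider the formal sum $\mathbb S=\bigoplus S^{k_1}\otimes\cdots\otimes S^{k_n}$. Define $m_i:V\otimes\mathbb S\to\mathbb S$ and $d_i:\mathbb S\to V\otimes\mathbb S$ by applying $m$ and $d$ to the $i$th factor, with the thin strand passing over the preceding factors. By (5), the corresponding double braidings satisfy
$$J_i=q^{-2}(1+d_im_i),\qquad J_i^{-1}=q^2(1-d_i\hat\mu_i^{-1}m_i).$$

Let $s_k$ be the braiding of factors $k$ and $k+1$. Naturality of the braiding gives
$$m_{k+1}s_k=s_km_k,\quad m_ks_k=s_km_{k+1}J_k^{-1},\quad d_{k+1}s_k=s_kd_k,\quad d_ks_k=s_kJ_kd_{k+1}.$$
Thus $u\mapsto s_k^{-1}us_k$ acts by exactly the formulas (4).

For $B=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_s}^{\pm1}$, put $\beta=s_{i_s}^{\pm1}\cdots s_{i_1}^{\pm1}$. Let $\mathcal B$ be the $\mathbb A$-algebra generated by the $m_id_j$ and $\hat\mu_i^{\pm1}$. Iterating (4) gives
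$$m_i\beta=\beta\sum_k\widetilde\Phi^L_{ik}m_k,\qquad d_j\beta=\beta\sum_kd_k\widetilde\Phi^R_{kj},\tag{6}$$
with coefficients in $\mathcal B$. These expressions become $\Phi^L,\Phi^R$ under the substitution $q=1$, $\hat\mu_i=\mu$, $m_id_j=-A_{ij}$.

Let $\Xi$ act on each summand of $\mathbb S$ by
$$x^{k_1}\,\theta_{k_1}^{-w}\,a^{\sum_i(k_1-k_i)}.$$
Write $\operatorname{Tr}$ for the sum of the quantum traces of the diagonal blocks. Then $\operatorname{Tr}(\Xi\beta)=\Psi$. For $u\in\mathcal B$, or $u=d_ju'm_i$ with $u'\in\mathcal B$, define
$$E(u)=\big(\operatorname{Tr}(\Xi\beta u)/\Psi\big)\big|_{q=1}.$$

If $u$ is a word, this trace is $a^e\langle D\rangle$ for a diagram $D$. The exponent $e=\sum_i(k_1-k_i)$ is independent of the base color and additive over the cords. Lemma 3.1 therefore shows that $E$ is defined, that it is a ring homomorphism on $\mathcal B$, and that
$$E(d_ju'm_i)=E(u')E(d_jm_i).$$

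Set $\mu=y$ and $\lambda=1/(ax)$. Define the $a_{ij}$ by $A_{ij}=-E(m_id_j)$. The diagonal entries are $1-y$, as required, and $E(\widetilde\Phi^{L})=\Phi^L$, $E(\widetilde\Phi^{R})=\Phi^R$.

To identify $\hat A$, use naturality and (5):
$$d_jm_i=\begin{cases}(1\otimes m_i)(c^{-1}\otimes1)(1\otimes d_j),&i<j,\\ (1\otimes m_i)(c\otimes1)(1\otimes d_j),&i>j,\\ qz+q(1\otimes m_i)(c\otimes1)(1\otimes d_i),&i=j.\end{cases}$$
The partial trace of $c^{\pm1}$ is $a^{\pm1}$. In the three cases, $-E(d_jm_i)$ is therefore $a^{-1}A_{ij}$, $aA_{ij}$ and $a^{-1}-ay$. That is,
$$-E(d_jm_i)=a\hat A_{ij}.\tag{7}$$

From the definition of $\Xi$, we have $m_i\Xi=\Xi\chi_im_i$ and $d_i\Xi=\Xi d_i\chi_i^{-1}$, where
$$\chi_1=x^{-1}a^{1-n}(aq^{-2}\hat\mu_1)^w,\qquad \chi_i=a\quad(i>1).$$
Inserting $\chi_i$ multiplies $E$ by $a\Lambda_{ii}$.

Finally, cyclicity of the trace gives
$$\operatorname{Tr}(\Xi\beta d_jm_i)=\operatorname{Tr}(m_i\Xi\beta d_j),\qquad \operatorname{Tr}(\Xi\beta m_id_j)=\operatorname{Tr}(d_j\Xi\beta m_i).$$
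Move the leading $m_i$ and $d_j$ past $\Xi\beta$ using (6). Divide by $\Psi$, set $q=1$, and use (7). The two identities become
$$a\hat A=a\Lambda\Phi^LA,\qquad A=a\hat A\Phi^R(a\Lambda)^{-1}.$$
These are the equations (2). ∎

### 3.4. Proof of Theorem B(3) and B(4)

In this augmentation, $\lambda$ and $U$ are algebraically independent. Since $\dim V_K\le2$, it gives a generic point of a two-dimensional component of $\overline{V_K}$. So $y$ is algebraic, and its irreducible polynomial $F_K(\lambda,\mu,U)$ divides $\mathrm{Aug}_K$.

On generating functions, $L$ acts by $x^{-1}$ and $M$ by $x\mapsto q^2x$. For a recurrence $\mathcal R$, the series $\mathcal R\Psi$ is a Laurent polynomial in $x$. It is therefore killed by a finite product of operators $M-q^{2i}$. Dividing this identity by $\Psi$ and setting $q=1$ gives
$$(y-1)^s\,\overline{\mathcal R}(\lambda,y,a)=0$$
for some $s$. Since $\mathsf p_K(1)=1$, we have $y\ne1$. As $y\in\mathbb Z[U^{\pm1}][[\lambda^{-1}]]$, the even and odd parts of $\overline{\mathcal R}$ in $a$ vanish separately at $y$. Hence $F_K$ divides $\overline{\mathcal R}$.

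For (4), the zero set of $\mathrm{Aug}_K$ is invariant under $(\lambda,\mu)\mapsto(U/\lambda,U/\mu)$ [N, §5]. Applying this symmetry to $\mu=1+(1-U)\mathsf p_K\lambda^{-1}+O(\lambda^{-2})$ gives the stated branch. ∎

## 4. A slope that augmentations of $K_p$ cannot have

Fix an odd $p\ge3$, and put $r=4p-1$.

**Proposition 4.1.** *Let $\mathbb F$ be algebraically closed, with a real-valued valuation $\nu$. No augmentation of $K_p$ in $\mathbb F$ satisfies*
$$U\ne1,\qquad \nu(U)=0,\qquad \nu(\mu)=3,\qquad \nu(\lambda\mu^{2r})=8p-3.$$

*Proof.* Present $K_p$ as a 4-braid by cabling $\sigma_1^p$. Suppose such an augmentation exists, and take $\rho$ from Proposition 2.1.

The companion torus has meridian $g'=g_1g_2$ and Seifert longitude $\ell'$. It splits the link exterior into two cable spaces, with groups $G_1$ and $G_2$.

* $G_1$ is generated by $h$ and the conjugate meridians $g'$ and $g''=g_3g_4$. Its regular fiber $f=h^2g^p=\ell'g'^{\,2p}$ is central.
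* $G_2$ is generated by $g_1,g',\ell'$, and $g_1,g_2$ are conjugate in it. Its regular fiber $\ell g_1^{2r}=\ell'^{\,2}g'^{\,r}=f^2g'^{-1}$ is central.

Put $F=\rho(f)$, $Y=\rho(g')$ and $Y'=\rho(g'')$. By (3), $C-1=(Y-1)Y'+(Y'-1)$ has rank four. Therefore
$$H:=\operatorname{im}(Y-1)=\langle d_1,d_2\rangle,\qquad H':=\operatorname{im}(Y'-1)=\langle d_3,d_4\rangle.$$
Both spaces are $F$-invariant. They are isomorphic as $F$-modules, since $g'$ and $g''$ are conjugate in $G_1$. The space $H$ is also $G_2$-invariant.

The fiber of $G_2$ acts on $d_1$ by a scalar $\kappa$ equal to $\lambda\mu^{2r}$ times a power of $U$. By conjugacy it acts on $d_2$ by the same scalar. Hence
$$F^2=\kappa Y\ \text{ on }H,\qquad \nu(\kappa)=8p-3.$$

The restriction $F|_H$ is not scalar. Otherwise $Y$ and $\rho(\ell')$ would be scalar on $H$, so $G_2$ would act on $H$ through an abelian group. This would force $J_1=J_2$ on $H$. But $(J_1-1)d_1=(\mu-1)d_1\ne0$, whereas $(J_2-1)d_1\in\mathbb Fd_2$.

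Let $f_1,f_2$ be the eigenvalues of $F|_H$, possibly equal, and put $\mu_i=f_i^2/\kappa$. Then $\mu_1\mu_2=\det Y|_H=\mu^2$.

Each space $E_i=\ker(F-f_i)\subset\mathbb F^4$ is two-dimensional and $G_1$-invariant. The operator $Y$ acts by $\mu_i$ on the line $E_i\cap H$ and trivially on the quotient. Hence $\det C|_{E_i}=\mu_i^2$.

Each of the two joint eigenvalues $(\xi,\eta)$ of $(T,C)$ on $E_i$ satisfies
$$\xi^2\eta^p=f_i,\qquad \xi=\frac{U-\eta}{1-\eta}.$$
If $\nu(\eta)\ne0$, then $\nu(\xi)=0$, so $\nu(\eta)=\nu(f_i)/p$. Consequently $2\nu(\mu_i)=j_i\nu(f_i)/p$ for some $j_i\in\{0,1,2\}$. Since $f_i^2=\kappa\mu_i$, this says
$$\nu(\mu_i)=\varphi(j_i)\,\nu(\kappa),\qquad \varphi(j)=\frac j{4p-j}.$$
Adding the two equations gives
$$\varphi(j_1)+\varphi(j_2)=\frac6{8p-3}=2\varphi(3/2).$$
If $j_1+j_2\ge3$, the left side is larger, because $\varphi$ is increasing and strictly convex. If $j_1+j_2\le2$, it is at most $\varphi(2)=1/(2p-1)$, which is smaller. This is a contradiction. ∎

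## 5. Every recurrence for $K_p$ has this slope

We isolate the coefficient of an irrational theta series in a limit of the colored invariants. This coefficient solves every recurrence. It is also an explicit determinant, whose classical curve we can compute.

In this section $n$ denotes the color.

### 5.1. A formula for the invariants

For a partition $R$, let $\theta_R=a^{|R|}q^{\kappa_R}$, where $\kappa_R=\sum_iR_i(R_i-2i+1)$. Define integers $c_R^{R'}$ by the Schur expansion
$$s_R(X_1^2,X_2^2,\dots)=\sum_{R'}c_R^{R'}s_{R'}(X).$$
For odd $s$, the cabling formula [RJ, MM] for zero-framed invariants is
$$P_R(K_{2,s})=\theta_R^{-2s}\sum_{R'}c_R^{R'}\theta_{R'}^{s/2}P_{R'}(K).$$
For $R=(n)$, the nonzero coefficients are $(-1)^{n-j}$, at $R_j=(n+j,n-j)$ with $0\le j\le n$. Apply the formula twice and use $r/2-2p=-1/2$:
$$P_n(K_p)=\theta_n^{-2r}\sum_{j=0}^n(-1)^{n-j}\theta_{R_j}^{-1/2}\sum_{R'}c_{R_j}^{R'}\theta_{R'}^{p/2}\dim R'.\tag{8}$$
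Here $\dim R'$ is the invariant of the unknot, and $\kappa_{R_j}=2n^2-4n+2j(j+1)$.

Put $b=a^2q^{-6}$ and $(b;q^2)_l=\prod_{i=0}^{l-1}(1-bq^{2i})$. Define
$$u(l)=q^{p\binom l2}\frac{(b;q^2)_l}{(q^2;q^2)_l},\qquad \vartheta(i)=\sum_{0\le j<|i|}(-1)^jq^{-j(j+1)}.$$
For $l=(l_1,\dots,l_4)$, put
$$\Delta(l)=\prod_{i<j}(q^{2l_i}-q^{2l_j}),\qquad i_\pm=\frac{(l_1-l_3)\pm(l_2-l_4)}4.$$

**Lemma 5.1.** *There are a nonzero $C_0\in\mathbb Q(q,a)$ and an integer $e$ such that*
$$P_n(K_p)=C_0\,(-a^{-6p-3}q^e)^n\,q^{-(2r+1)n^2}Q_n,$$
*where*
$$Q_n=\sum_l\big(\vartheta(i_+)-\vartheta(i_-)\big)\,\Delta(l)\prod_{i=1}^4u(l_i).\tag{9}$$
*The sum is over odd $l_1>l_3\ge1$ and even $l_2>l_4\ge0$, with $\sum l_i=4n+6$.*

*Proof.* The Cauchy identity gives
$$\sum_Rc_R^{R'}s_R(v_1^2,v_2^2)=s_{R'}(v_1,-v_1,v_2,-v_2).$$
So only partitions $R'$ with at most four rows occur in (8). By the bialternant formula, the right side vanishes unless two of the numbers $R'_i+4-i$ are odd and two are even.

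In that case, arrange these numbers as $l$ in the statement, and let $\varepsilon$ be the sign of the rearrangement. The bialternant factors as $\varepsilon$ times the product of two irreducible $GL_2$ characters, of dimensions $(l_1-l_3)/2$ and $(l_2-l_4)/2$. By the Clebsch–Gordan rule, $c_{R_j}^{R'}$ is $\varepsilon$ for $|i_-|\le j<i_+$, and zero otherwise.

The hook-content formula and the definition of $\kappa_{R'}$ give
$$\varepsilon\dim R'=C_1(q/a)^{4n}\Delta(l)\prod_i\frac{(b;q^2)_{l_i}}{(q^2;q^2)_{l_i}},\qquad \kappa_{R'}=\sum_il_i(l_i-1)-24n-8,$$
where $C_1\ne0$ is independent of $R'$ and $n$. Substitute in (8) and sum over $j$. ∎

Fix a recurrence $\mathcal R$ for $K_p$. By the lemma, it gives a recurrence $\mathcal R'=\sum_j\beta_j(M,a,q)L^j$ for $Q_n$ such that
$$\sum_j\beta_j(\mu,a,1)L^j=\overline{\mathcal R}\big(-a^{-6p-4}\mu^{-2r-1}L,\ \mu,\ a\big).\tag{10}$$

### 5.2. A second solution of the recurrence

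Fix $k\in\mathbb Z$. Let $N\to\infty$ through odd integers, and specialize
$$t=q^{-N},\qquad a=q^3t,\qquad n=k+\frac{N-3}2.$$
Then $b=t^2$, $q^{2n}=q^{2k-3}t^{-1}$, and $\sum l_i=2N+4k$.

We work in $\mathbb C((q^{-1}))$, where $\deg$ denotes the highest power of $q$. For coefficients $c_i$ in this field, write $X_N\sim\sum_{i\ge i_0}c_it^i$ if
$$\limsup_{N\to\infty}\frac1N\deg\Big(X_N-\sum_{i<j}c_iq^{-Ni}\Big)\le-j\quad\text{for every }j.$$
Such an expansion is unique. Expansions respect sums and multiplication by Laurent polynomials in $t$.

The sequence $u$ satisfies
$$(1-q^{2l+2})u(l+1)=q^{pl}(1-bq^{2l})u(l).\tag{11}$$
Under our specialization, $u(l)=0$ for $l>N$, and $u(N-s)=u(N)\tilde u(s)$, where
$$\tilde u(s)=\prod_{i=1}^sq^{pi}t^{p-2}\,\frac{t^2-q^{2-2i}}{1-q^{-2i}}.$$
As elements of $\mathbb C(q)[t]$, the polynomials $u(l)$ and $\tilde u(s)$ have $t$-orders $0$ and $(p-2)s$.

Define
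$$Z_k=\sum\tilde u(s_1)\tilde u(s_2)u(l_3)u(l_4)\,\Delta(N-s_1,N-s_2,l_3,l_4)\in\mathbb C(q)((t)).\tag{12}$$
The sum is over nonnegative integers with $s_1,l_4$ even, $s_2,l_3$ odd, and $l_3+l_4-s_1-s_2=4k$. In $\Delta$ we replace $q^N$ by $t^{-1}$.

Each factor $\Delta$ has $t$-order $-10$, so the sum converges. For $k=0$, the unique term of lowest order is $(s_1,s_2,l_3,l_4)=(0,1,1,0)$. Hence $Z_0\ne0$.

**Lemma 5.2.** *For every $k\in\mathbb Z$,*
$$\sum_j\beta_j(q^{2k-3}t^{-1},q^3t,q)\,Z_{k+j}=0.$$

*Proof.* Put $\vartheta_\infty=\sum_{j\ge0}(-1)^jq^{-j(j+1)}$. We claim that
$$Q_n/u(N)^2\sim\vartheta_\infty Z_k+Y_k\quad\text{for some }Y_k\in\mathbb C(q)((t)).\tag{13}$$

For $0\le l\le N$,
$$\deg u(l)=\frac{p-2}2l^2-\frac{p+2}2l=\frac lN\deg u(N)-\frac{p-2}2\,l(N-l).$$
Also $\deg\Delta\le12N$ and $\deg\vartheta\le0$. Put $\|l\|=\sum_i\min(l_i,N-l_i)$. After division by $u(N)^2$, the term of (9) indexed by $l$ has degree at most
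$$\big(C_k-\|l\|/4\big)N,$$
where $C_k$ is independent of $N$ and $l$. So only terms with bounded $\|l\|$ affect any given order of the expansion.

For large $N$, such a term has exactly two indices near $N$ and two near $0$. The possible distances from these endpoints form a finite list independent of $N$. For each entry of the list, $\Delta(l)\prod_iu(l_i)/u(N)^2$ is a fixed element of $\mathbb C(q)[t^{\pm1}]$. There are two cases.

* If the two large indices have the same parity, then $i_+$ and $i_-$ are independent of $N$. The factor $\vartheta(i_+)-\vartheta(i_-)$ is a fixed Laurent polynomial in $q$.
* Otherwise the large indices are $l_1,l_2$. Then $i_-$ is independent of $N$, while $i_+=N/2+O(1)$. Hence $\vartheta(i_+)-\vartheta_\infty$ has degree $-N^2/4+O(N)$ and does not affect the expansion.

The terms multiplying $\vartheta_\infty$ are exactly those of (12). This proves (13).

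Now apply $\mathcal R'$. Its shifts change $k$ and leave $N$ fixed. By uniqueness of expansions, $\vartheta_\infty Z_k+Y_k$ satisfies the stated recurrence. The series $\vartheta_\infty$ is infinite and has unbounded gaps, so it does not lie in $\mathbb C(q)$. Comparing coefficients of each power of $t$ shows that $Z_k$ satisfies the recurrence on its own. ∎

### 5.3. The second solution is a determinant

Exterior powers of difference systems are used in a similar way for torus knots in [HS].

Work in the field $\mathbb C(q^{1/2})((v))((t))$. Let $\sigma^{1/2}$ be the substitution $v\mapsto q^{1/2}v$, with square $\sigma$. Put
$$Z=\sum_kZ_kv^{4k}\neq0,\qquad L=v^{-4},\qquad M=q^{-3}t^{-1}\sigma^{1/2}.$$
Lemma 5.2 says that $\mathcal R'Z=0$.

Define $G(v)=\sum_{l\ge0}u(l)v^l$, $\widetilde G(v)=\sum_{s\ge0}\tilde u(s)v^{-s}$, and
$$\mathcal D(v,\tau)=1-\tau^2-v\tau^p(1-b\tau^2).$$
Consider the four pairs
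$$(G_i,\eta_i)=(\widetilde G(v),t^{-1}),\quad(\widetilde G(-v),-t^{-1}),\quad(G(v),1),\quad(G(-v),-1).$$
By (11) and the identity $\mathcal D(-v,-\tau)=\mathcal D(v,\tau)$, each satisfies $\mathcal D(v,\eta_i\sigma)G_i=0$.

For a set $I$ of four nonnegative integers, put
$$\Omega_I=\det\big((\eta_i\sigma)^jG_i\big)_{1\le i\le4,\ j\in I}.$$
In $\Omega_{\{0,2,4,6\}}$, replace each pair of rows by its even and odd parts in $v$, and expand multilinearly. The Vandermonde formula shows that the coefficient of $v^{4k}$ is $\pm4Z_k$, with sign independent of $k$. Therefore
$$Z=\pm\frac1{16}\sum_{\zeta^4=1}\Omega_{\{0,2,4,6\}}(\zeta v).\tag{14}$$

Let $\Omega$ be the vector of the $\Omega_I$ with $I\subset\{0,\dots,p+1\}$. The common difference equation expresses every other $\Omega_I$ in terms of these, with Laurent polynomial coefficients. Since $\eta_1\eta_2\eta_3\eta_4=t^{-2}$, it also gives
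$$t^{-2}\sigma\Omega=\big(\textstyle\bigwedge^4\mathsf C(v)\big)\Omega,\tag{15}$$
where $\mathsf C(v)$ is the companion matrix of $\mathcal D(v,\tau)$. This matrix is invertible over $\mathbb Z[v^{\pm1},t^{\pm1}]$.

Put $\Bbbk=\mathbb C(t,v)$. At $q=1$ we have $a=t$.

**Lemma 5.3.** *There is $\mu_0\in\overline\Bbbk$, whose square is a product of four distinct roots of $\mathcal D(v,\tau)$, such that*
$$\overline{\mathcal R}\big(-a^{-6p-4}\mu_0^{-2r-1}v^{-4},\ \mu_0,\ a\big)=0.$$

*Proof.* Let $\mathcal O$ be the localization of $\mathbb C[q^{1/2},t,v]$ at the prime $\varpi=q^{1/2}-1$. It is a discrete valuation ring with residue field $\Bbbk$.

Let $\mathcal L$ be the $\mathcal O$-span of the entries of $\Omega(\zeta v)$ and $\Omega(\zeta q^{1/2}v)$, for $\zeta^4=1$. It is finitely generated and torsion-free, hence free. It contains $Z$ by (14), and it is stable under $M^{\pm1}$ by (15).

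On $\mathcal L/\varpi\mathcal L$, the operator $M$ is $\Bbbk$-linear. By (15), every eigenvalue of $M^2$ there is an eigenvalue of some $\bigwedge^4\mathsf C(\zeta v)$. It is thus a product of four distinct roots of $\mathcal D(\zeta v,\tau)$.

Divide $Z$ by a power of $\varpi$ so that it lies in $\mathcal L\setminus\varpi\mathcal L$. Its reduction is a nonzero vector killed by $\sum_j\beta_j(M,a,1)v^{-4j}$. This Laurent polynomial in $M$ must therefore vanish at an eigenvalue of $M$. Replacing $v$ by $\zeta^{-1}v$ leaves $v^{-4}$ unchanged, and (10) finishes the proof. ∎

### 5.4. Proof of Theorem C

We first show that all possible $\mu_0$ in Lemma 5.3 are conjugate over $\Bbbk$.

The Galois group of $\mathcal D$ contains the monodromy group of the rational function
$$v=\frac{1-\tau^2}{\tau^p(1-b\tau^2)}.$$
This group is transitive on the $p+2$ roots. It contains a $p$-cycle, coming from $v=\infty$.

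It is also primitive. Indeed, blocks of size greater than one have size at least three, since $p+2$ is odd. A block containing a fixed point of the $p$-cycle must then contain all $p$ moved points, and hence all the roots.

The critical points other than $0,\infty$ satisfy
$$p(1-\tau^2)(1-b\tau^2)+2(1-b)\tau^2=0.$$
Their critical values form two pairs $\pm v_1,\pm v_2$. As $b\to0$, one pair has $\tau^2\to p/(p-2)$ and a nonzero finite limit for $v^2$. The other has $b\tau^2\to(p-2)/p$ and $v^2\to0$. So for generic $b$ these four critical points are simple and have distinct values. The group therefore contains a transposition. Being primitive, it is the full symmetric group.

Choose a valuation $\nu$ on $\overline\Bbbk$, trivial on $\mathbb C(t)$, with $\nu(v)=-2p$. The Newton polygon of $\mathcal D$ gives $p$ roots of valuation $2$ and two roots of valuation $0$. All are Laurent series in $v^{-1/p}$, so the splitting field has value group $2\mathbb Z$.

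Take three roots of valuation $2$ and one of valuation $0$. Their product has valuation $6$, so it is not a square in the splitting field. Its two square roots are therefore conjugate. Together with the Galois group computation, this proves that all possible $\mu_0$ are conjugate.

We may thus fix, independently of $\mathcal R$, a choice with $\nu(\mu_0)=3$. Put $\lambda_0=-a^{-6p-4}\mu_0^{-2r-1}v^{-4}$. Then
$$\nu(\mu_0)=3,\qquad \nu(\lambda_0\mu_0^{2r})=8p-3,\qquad \nu(\lambda_0)=3-16p.$$
Each of $\lambda_0$ and $\mu_0$ is transcendental over $\mathbb C(a)$. Hence $(\lambda_0,\mu_0,a)$ is a generic point of an irreducible hypersurface $\Gamma_p=0$, whose equation involves both $\lambda$ and $\mu$. By Lemma 5.3, $\Gamma_p$ divides the classical limit of every recurrence.

If $\Gamma_p$ divided $\mathrm{Aug}_{K_p}$, then $(\lambda_0,\mu_0,a^{-2})$ would be a generic point of a component of $\overline{V_{K_p}}$. It would lift to an augmentation in $\overline\Bbbk$, contradicting Proposition 4.1.

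It remains to compute $\Gamma_3$. The five roots of $\mathcal D$ have product $-1/(bv)$, so the omitted root is $-1/(bv\mu_0^2)$. Substitute it into $\mathcal D$, use $b=U^{-1}$, and write $v^{-2}=U^{-2}\mu_0^4\xi$. This gives
$$\xi^2-(U-\mu_0^2)\xi-\mu_0^2=0,\qquad \lambda_0=-U^7\mu_0^{-15}\xi^2.$$
Eliminating $\xi$ yields the polynomial in Theorem C. It is irreducible because $(U-\mu^2)^2+4\mu^2$ is not a square in $\mathbb C(a,\mu)$. ∎
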